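\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sG}{\mathsf G}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\sx}{\mathsf x}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Critical corrections of large deviations]{Critical corrections of large deviations for random walks in static random environment in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
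We consider a random walk in a static i.i.d.\ elliptic environment on $\Z^3$ which satisfies Sznitman's condition (T). We prove that the second order corrections to the quenched large deviations of its exit distribution converge to the critical two-dimensional stochastic heat flow. If the local drift is not confined to a plane, the limit appears at distance $N$ for deviations of order $N/\sqrt{\log N}$. The law of the environment is fixed, no smallness is assumed, and the walk is free to backtrack.
\end{abstract}

\section{Introduction}

A random walk in random environment on $\Z^d$ is a Markov chain whose jump probabilities are sampled independently at each site and then frozen. If the walk drifts in some direction, the quenched probability of an atypical displacement resembles the partition function of a directed polymer in dimension $(d-1)+1$. The size of the deviation plays the part of the inverse temperature. One therefore expects the second order corrections of the large deviations to have the scaling limits of polymers.

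For directed walks in dimension $1+1$ there are several results of this kind. Tracy--Widom corrections were found for the Beta random walk by Barraquand and Corwin \cite{BC}, for a wider range of parameters by Oviedo, Panizo and Ram\'irez \cite{OPR}, and for general environments close to an axis in \cite{GRSZ}. The KPZ equation appears at deviations of order $t^{3/4}$ \cite{DDP,P}. The article \cite{OPR} also treats a static Dirichlet environment with varying parameters, on events which force the trajectory to be directed. It raises the question of events to which backtracking really contributes.

Dimension three is the borderline case. For $d\ge4$, the quenched and averaged rate functions agree near the velocity for non-nestling walks \cite{Y}, and on large sets at low disorder \cite{BMRS}. For $d=2,3$, Yilmaz and Zeitouni \cite{YZ} found a class of walks for which they differ. On the polymer side, the transition in dimension $2+1$ is described by the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ}. Drillick and Parekh \cite{DP} conjectured that it also governs walks in space-time environments on $\Z^2$. Drillick, Hou and Parekh \cite{DHP} recently proved this for a large class of directed linear flows. To our knowledge, no such limit has been obtained for a walk which returns to the environment it has already seen.

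In this article we first prove convergence to the critical stochastic heat flow for the classical static model on $\Z^3$, under ellipticity and condition (T). As a second result we identify the order of the critical scale. For this we show that the effective strength of the disorder cannot be cancelled by backtracking, except under an explicit degeneracy of the local drift.

The main difficulty is that the model is not a flow with independent increments. The exit distributions of successive half-spaces compose exactly, but they are dependent. The crossing probabilities of successive slabs are independent, but they do not compose. Moreover, walks in the same environment interact with strength of order one and with unbounded range, while their exponential moments must be controlled exactly at criticality.

Several tools come from earlier work. Common regenerations of several walks were used in \cite{BZ,RS}. A scattering length, and products of two-body functions as trial functions, are familiar from the dilute Bose gas (see \cite{LY}). Lindeberg's method was applied to the heat flow in \cite{CSZ}, and our exchange of time blocks is close in spirit to \cite{T}. The only result about the heat flow that we use is the convergence theorem of \cite{CSZ}.

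\section{Main results}

We write the sites of $\Z^3$ as $\sx=(n,x)$ with $x\in\Z^2$, and call $n\in\Z$ the \emph{level}. An environment $\omega$ assigns to each site a probability vector $\omega(\sx,\cdot)$ on the six unit vectors. Under $\mathbb P$, with expectation $\E$, these vectors are i.i.d.\ and \emph{elliptic}: all their entries are a.s.\ positive. Let $P_{\sx,\omega}$ be the quenched law of the walk $(X_j)$ started at $\sx$, and $P_\sx=\E P_{\sx,\omega}$ its averaged law.

Let $T_n$ be the hitting time of level $n$, and $D$ the first time below the starting level. A level $n$ above the starting one is a \emph{regeneration level} if the walk never goes below $n$ after $T_n$. Let $\tau$ be the hitting time of the first such level. We assume throughout Sznitman's condition \cite{S}:
\begin{itemize}
\item[(T)] $P_0$-a.s.\ the level of $X_j$ tends to $+\infty$, and $E_0[\exp(c\max_{j\le\tau}|X_j|)]<\infty$ for some $c>0$.
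\end{itemize}
It holds, for instance, for uniformly elliptic walks which are non-nestling, or satisfy Kalikow's condition, in the first coordinate direction. We do not require uniform ellipticity, so Dirichlet environments satisfying (T) are included.

By \cite{SZ}, $P_0(D=\infty)>0$, and the portions of the trajectory between successive regenerations are i.i.d., with the law of the first portion under $P_0(\cdot\,|D=\infty)$. Write $X_\tau=(\mathsf L,Y)$. For small $\lambda\in\R^2$ define the analytic function $\Lambda$ by
\[
E_0\big[e^{\lambda\cdot Y-\Lambda(\lambda)\mathsf L}\,\big|\,D=\infty\big]=1,
\qquad\text{and put}\quad v=\nabla\Lambda(\lambda),\quad\Sigma=\nabla^2\Lambda(\lambda).
\]
The matrix $\Sigma$ is positive definite by ellipticity. The typical slope of the walk is $v(0)$. We study exits with slope $v(\lambda)$, through the tilted kernel
\[
\mathcal P_{a,b}(x,y)=e^{\lambda\cdot(y-x)-(b-a)\Lambda(\lambda)}\,P_{(a,x),\omega}\big(X_{T_b}=(b,y)\big).
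\]
Given a scale $N$ and a matrix $A$ with $A\Sigma A^{\top}=I$, let
\[
\iota_n(x)=N^{-1/2}A(x-nv),\qquad\fm=\big(N\sqrt{\det\Sigma}\big)^{-1}.
\]
Thus $\fm$ is the area of a cell of the rescaled lattice. For $0\le s<t$, with $a=\lfloor Ns\rfloor$ and $b=\lfloor Nt\rfloor$, define a random measure on $\R^2\times\R^2$ by
\begin{equation}\label{resc}
\mathcal P^\lambda_{s,t}=\fm\sum_{x,y}\mathcal P_{a,b}(x,y)\,\delta_{(\iota_a(x),\iota_b(y))}.
\end{equation}

We now recall the limit. Consider the directed polymer built on the simple random walk $S$ on $\Z^2$, with weights $e^{\beta\eta_{n,x}-\beta^2/2}$ and i.i.d.\ standard Gaussian $\eta_{n,x}$. Let $R_N=\sum_{n=1}^NP(S_{2n}=0)$. Theorem 1.1 of \cite{CSZ} states that if
\begin{equation}\label{csz}
e^{\beta^2}-1=R_N^{-1}\Big(1+\frac{\theta+o(1)}{\log N}\Big),
\end{equation}
then the diffusively rescaled point-to-point partition functions converge in finite-dimensional distributions, as random measures with the vague topology. The limit is the \emph{critical stochastic heat flow} with parameter $\theta$. We denote by $\mathscr Z$ the flow with $\theta=0$. We dilate space by $\sqrt2$ and normalize the mass so that $\E\mathscr Z_{s,t}(dx,dy)=p_{t-s}(y-x)\,dx\,dy$, where $p_t$ is the standard heat kernel.

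\begin{theorem}\label{one}
There is a real analytic function $\mathfrak g$ near $0\in\R^2$, with $\mathfrak g(0)=0$, and, whenever $\mathfrak g(\lambda)>0$, a scale $N=N(\lambda)$ with
\[
\log N(\lambda)=\frac1{\mathfrak g(\lambda)}+O(1),
\]
such that the following holds. As $\lambda\to0$ along any sequence with $\mathfrak g(\lambda)>0$, the family $(\mathcal P^\lambda_{s,t})_{0\le s<t}$ converges in finite-dimensional distributions to $(\mathscr Z_{s,t})_{0\le s<t}$.
\end{theorem}

Both $\mathfrak g$ and $N$ are given in (\ref{defN}), in terms of two walks in the same environment. Our second result says when $\mathfrak g$ is positive. Let $\mathbf d=\sum_e\omega(0,e)e$ be the local drift. For $\eta\in\R^2$ let $\ell_\eta(n,x)=\eta\cdot(x-nv(0))$.

\begin{theorem}\label{two}
We have $\mathfrak g(\lambda)=\lambda\cdot\Gamma\lambda+O(|\lambda|^3)$ for a positive semidefinite matrix $\Gamma$. Furthermore, $\eta\cdot\Gamma\eta>0$ unless $\ell_\eta(\mathbf d)=0$ a.s.
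\end{theorem}

In particular, suppose that $\mathbf d$ is not a.s.\ confined to a plane through the origin. Then Theorem \ref{one} applies to every sequence $0\ne\lambda\to0$, and $\log N\asymp|\lambda|^{-2}$. The critical deviation $N(v(\lambda)-v(0))$ is then of order $N/\sqrt{\log N}$.

The following corollary states the result directly for the correction to the averaged probability.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{one}, the random measures
\[
\fm^2\sum_{x,y}\frac{P_{(a,x),\omega}(X_{T_b}=(b,y))}{P_{(a,x)}(X_{T_b}=(b,y))}\,\delta_{(\iota_a(x),\iota_b(y))}
\]
converge in finite-dimensional distributions to $\mathscr Z_{s,t}(dx,dy)/p_{t-s}(y-x)$.
\end{corollary}

These results concern exit distributions, averaged over diffusive windows. We do not treat the position at a fixed time or the fluctuations from a single starting point. Nor do we determine the sign of $\mathfrak g$ in the degenerate directions of Theorem \ref{two}.

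In Section \ref{s3} we prove Theorem \ref{one} and Corollary \ref{cor}. Theorem \ref{two} is proved in Section \ref{s4}. Constants $c,C$ may change from line to line and do not depend on $\lambda$, which is always small. We write $\br z=1+|z|$. Rescaled times are confined to a fixed interval $[0,\bar t]$.

\section{Proof of Theorem \ref{one}}\label{s3}

In Section \ref{sb} we cut the trajectories into independent pieces. In Section \ref{s2w} we analyze two walks and define the critical scale. Section \ref{s3w} bounds third moments at that scale. Section \ref{ssm} contains the smoothing and covariance estimates, and in Section \ref{sli} we exchange the walk for a polymer, one block at a time.

\subsection{Bridges and common regenerations}\label{sb}

A \emph{bridge} from $(a,x)$ to $(b,y)$ is a nearest-neighbor path whose vertices, except the last, have levels in $[a,b)$. Its \emph{weight} is its quenched probability times $e^{\lambda\cdot(y-x)-(b-a)\Lambda}$. Let $Z_{a,b}(x,y)$ be the total weight of these bridges, with $Z_{a,a}$ the identity. It depends only on the levels in $[a,b)$. Put $G_n(y)=\E Z_{0,n}(0,y)$.

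A level is a \emph{cut} of a path if the path does not go below it after first reaching it. An \emph{initial $k$-tuple} consists of $k$ paths started on level $0$ and stopped on first reaching some level $n\ge1$, with no common cut in $(0,n)$. Its \emph{size} is $n$ plus the largest displacement along one of its paths. Weights are defined as above. If all its paths are bridges, we call it \emph{irreducible}.

Given a partition $\mathfrak p$ of $\{1,\dots,k\}$, let paths in the same block use the same environment, and let different blocks use independent ones. Let $Q^{\mathfrak p}(\bx,\by;n)$ be the total expected weight of the irreducible tuples from $\bx\in(\Z^2)^k$ on level $0$ to $\by$ on level $n$. We write $Q_k$ when there is one block, and $Q_k^0$ when all blocks are singletons. Splitting at common cuts gives
\[
\sG^{(k)}_n(\bx,\by):=\E\prod_{i=1}^kZ_{0,n}(x_i,y_i)=\sum_{m\ge0}Q_k^{*m}(\bx,\by;n).
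\]
In the same way, $Q^0_k$ generates $G_n^{\otimes k}$. A kernel acts on a function of $\by$ by summation over $\by$ and $n$. Define
\[
\pi(x)=P_{(0,x),\omega}(D=\infty),\qquad h_k(\bx)=P_0(D=\infty)^{-k}\,\E\prod_{i=1}^k\pi(x_i).
\]
Let $h^{\mathfrak p}$ be the product of these functions over the blocks of $\mathfrak p$.

\begin{lemma}\label{reg}
Let $k\le3$. The following are satisfied.
\begin{itemize}
\item[(i)] $c\le h_k\le C$, and $Q^{\mathfrak p}h^{\mathfrak p}=h^{\mathfrak p}$ when $\lambda=0$.
\item[(ii)] Uniformly in $\bx$, $\mathfrak p$ and small complex $\lambda$, the sum over initial tuples from $\bx$ of $|\text{expected weight}|\,e^{c\,\mathrm{size}}$ is bounded.
\item[(iii)] Suppose that $\mathfrak p'$ is obtained from $\mathfrak p$ by splitting a block into two groups, whose starting points are at distance at least $r$. Then $|h^{\mathfrak p}-h^{\mathfrak p'}|(\bx)\le Ce^{-cr}$, and
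\[
\sum_{\by,n}|Q^{\mathfrak p}-Q^{\mathfrak p'}|(\bx,\by;n)\,e^{c(n+|\by-\bx|)}\le Ce^{-cr}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By ellipticity, the event $\{\pi(0)>0\}$ is invariant under shifts within level $0$. It has positive probability, hence probability one. Choose $\epsilon$ with $\mathbb P(\pi(0)<\epsilon)\le1/6$. Then $\E\prod_i\pi(x_i)\ge\epsilon^3/2$, which gives the bounds in (i).

Run $k$ walks from $\bx$, and suppose that each has been stopped on first reaching level $l$. The environment on levels $\ge l$ is unexplored. Hence, with conditional probability at least $c$, level $l$ is a common regeneration level. Otherwise, let $l'$ be the smallest level such that some walk falls below $l$ before reaching $l'$. This level is determined by the walks stopped at $l'$, so we can restart there.

A walk which reaches level $l+m$ and then falls below $l$ has no regeneration level in $(l,l+m]$. Applying (T) to each walk separately, the conditional probability of $\{m\le l'-l<\infty\}$ is at most $Ce^{-cm}$. The first common regeneration level thus has an exponential tail.

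Before $T_n$, a single walk uses at most $n$ of its own regeneration portions. So its displacement exceeds $Cn$ with probability at most $Ce^{-n}$. It follows that the initial tuple traced by the walks, up to their first common regeneration, has an exponential moment of its size.

When $\lambda=0$, the probability of tracing a given initial tuple ending at $\by$ is its expected weight times $P_0(D=\infty)^kh^{\mathfrak p}(\by)$. Summing over irreducible tuples gives the identity in (i). We also get (ii), since the tilt is at most $e^{C|\lambda|\,\mathrm{size}}$.

In (iii), a tuple has the same expected weight for $\mathfrak p$ and $\mathfrak p'$ unless the two groups share a site, which forces size at least $r/2$. Finally, by (T), $\pi(x)$ is within $Ce^{-cr}$ in $L^1$ of the quenched probability of moving a distance $r/3$ before time $D$. These approximations are independent for the two groups.
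\end{proof}

For $\lambda=0$, $Q_1$ is the law of $(\mathsf L,Y)$ given $D=\infty$. So $Q_1$, and hence $Q_k^0$, are probability kernels for every real $\lambda$. Let $1/u$ be the mean level increment under $Q_1$. Let $p_n^\Sigma$ be the Gaussian density with mean $nv$ and covariance $n\Sigma$, and let $\nabla$ denote lattice differences.

\begin{lemma}\label{llt}
We have $\sum_xG_n(x)=u+O(e^{-cn})$. For $n\ge1$ and $j=0,1,2$,
\[
n^{3/2}|G_n(x)-u\,p_n^\Sigma(x)|+n^{1+j/2}|\nabla^jG_n(x)|\le Ce^{-c|x-nv|/\sqrt n}.
\]
\end{lemma}

\begin{proof}
This is the local limit theorem for a renewal process with exponential moments. We have $\sum_{n,x}s^ne^{ik\cdot x}G_n(x)=(1-\hat Q_1(s,k))^{-1}$, where $\hat Q_1$ is the corresponding transform of $Q_1$. By ellipticity $Q_1$ charges every displacement across one level. Hence, for $|s|\le1$ and real $k$, the denominator vanishes only at $s=1$, $k\in2\pi\Z^2$. Taking the residue,
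\[
\hat G_n(k)=u(\lambda+ik)\,e^{n(\Lambda(\lambda+ik)-\Lambda(\lambda))}+O(e^{-cn})
\]
for small complex $k$. Elsewhere in a complex neighborhood of the torus, $\hat G_n(k)=O(e^{-cn})$. Now invert the Fourier transform on a contour shifted by $c/\sqrt n$ in the direction of $x-nv$.
\end{proof}

In particular $u(0)=P_0(D=\infty)$.

\medskip
\noindent\emph{The reference polymer.} After an affine change of coordinates, the polymer of (\ref{csz}) makes steps $(1,e)$, with $e\in\{0,1\}^2$. A step from $(n,x)$ has weight $\frac14e^{\beta\eta_{n,x}-\beta^2/2}$. Here every level is a cut, $u=1$, $h_k=1$ and $\Sigma=I/4$. Lemmas \ref{reg} and \ref{llt} are immediate, with $\beta$ as the small parameter. Sections \ref{s2w}--\ref{ssm} use only these lemmas, the independence of the sites, and the irreducibility of $Q_2,Q_3$ in relative coordinates. They therefore apply to both models.

\subsection{Two walks and the critical scale}\label{s2w}

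For a translation-invariant kernel $K$ on pairs, write $K(z;y,z';n)$ for its entry from $(0,z)$ to $(y,y+z')$ across $n$ levels. For $\operatorname{Re}E\ge0$ and $\xi\in\R^2$, put
\[
\hat K(z,z')=\sum_{n,y}K(z;y,z';n)\,e^{-En+i\xi\cdot(y-nv)},\qquad\nu=|E|^{1/2}+|\xi|.
\]
This transform turns convolutions into matrix products. Write $\sG=\sG^{(2)}$, and let $\sG_n(z,z')$ be $\sG$ summed over $y$. Put $W=Q_2-Q_2^0$ and $\sT=W+W*\sG*W$, so that
\begin{equation}\label{dyson}
\sG=G^{\otimes2}+G^{\otimes2}*\sT*G^{\otimes2}.
\end{equation}
Let $\sW$ be $\hat W$ at $E=0$, $\xi=0$. By Lemma \ref{reg},
\begin{equation}\label{Wb}
|\hat W(z,z')|+\nu^{-1}|(\hat W-\sW)(z,z')|\le Ce^{-c(|z|+|z'|)}.
\end{equation}

The transform of $G^{\otimes2}$ is the convolution kernel $R(z'-z)$, where
\[
R(z)=\sum_{n\ge0}e^{-En}O_n(z,\xi),\qquad O_n(z,\xi)=\sum_yG_n(y)G_n(y+z)e^{i\xi\cdot(y-nv)}.
\]
Let $c_0=u^2/(4\pi\sqrt{\det\Sigma})$. For $|\xi|\le1$, Lemma \ref{llt} gives
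\[
O_n(z,\xi)=\frac{c_0}ne^{-n\,\xi\cdot\Sigma\xi/4}+O(\br zn^{-3/2}).
\]
The error term changes by at most $C|\xi|n^{-1/2}$ when $\xi$ is replaced by $0$. Define $c_1=c_1(\lambda)$, which is bounded, by $\sum_{n\le m}O_n(0,0)=c_0\log m+c_1+o(1)$. Splitting the sum at $n=1/\nu$, we obtain for small $\nu$
\begin{equation}\label{Rexp}
R(z)=L-\fa(z)+O(\br z\nu^{1/2}),\qquad L=c_1-c_0\log\big(e^{\gamma}(E+\xi\cdot\Sigma\xi/4)\big).
\end{equation}
Here $\gamma$ is Euler's constant, and $\fa(z)=\sum_n(O_n(0,0)-O_n(z,0))$ is the potential kernel of the symmetric random walk on $\Z^2$ defined by $Q_2^0$. We use the standard facts $Q^0_2\fa-\fa=\delta_0$, $\fa(z)\asymp\log\br z$ and $|\nabla\fa(z)|\le C/\br z$.

For $E=\mu>0$ and $\xi=0$ we write $R_\mu$ and $L_\mu$. Then $0\le R_\mu(z)\le R_\mu(0)$. Summing the bounds of Lemma \ref{llt} gives
\begin{equation}\label{Rb}
|\nabla^jR_\mu(z)|\le C\br z^{-j}\quad(j=1,2),\qquad R_\mu(z)\ge c\log(1/\mu)\quad\text{if }|z|\le\mu^{-1/4}.
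\end{equation}
Let $\mathcal B$ be the space of functions on $\Z^2$ with norm $\sup_z|f(z)|/\br z^2$. We regard $\fa$ as a convolution operator.

\begin{lemma}\label{inv}
For small $\lambda$, the operators $1+\fa\sW$ and $1+\fa\sW^\top$ have uniformly bounded inverses on $\mathcal B$. The quantities
\[
\psi=(1+\fa\sW)^{-1}1,\qquad w=\sum_z(\sW\psi)(z)
\]
are analytic in $\lambda$. When $\lambda=0$, we have $\psi=h_2$ and $w=0$.
\end{lemma}

\begin{proof}
Let $\lambda=0$. Suppose that $(1+\fa\sW)f$ equals a real constant $b$, and put $\sigma=\sW f$. Then $f=b-\fa\sigma$, so $Q_2f=f$. Also $f(z)=b-\fa(z)\sum\sigma+o(1)$ as $|z|\to\infty$.

By Lemma \ref{reg}, $f/h_2$ is harmonic for an irreducible Markov chain, and $h_2\to1$ at infinity. If $\sum\sigma\ne0$, then $f/h_2$ is non-constant and attains a global extremum, which is impossible. Hence $\sum\sigma=0$, and the maximum principle gives $f=bh_2$.

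Since $\fa\sW$ is compact on $\mathcal B$, the case $b=0$ gives invertibility. The case $b=1$ identifies $\psi$ and $w$. If $(1+\fa\sW^\top)f=0$, then $\sW^\top f$ annihilates the range of $1+\fa\sW$, so $f=0$.

Finally, $\sW$ is analytic in $\lambda$ by Lemma \ref{reg}. So is $\fa$, by its Fourier representation. The claims therefore extend to small $\lambda$.
\end{proof}

We now define
\begin{equation}\label{defN}
\mathfrak g=c_0w,\qquad\text{and, if }w>0,\qquad c_0\log N+c_1=1/w.
\end{equation}
We will take $E=\mu$ small, in one of two regimes. Put $\Xi=1-wL_\mu$.
\begin{itemize}
\item[(C)] $w>0$ and $\mu=M/N$, where $M\ge3$ is fixed and $\lambda$ is small depending on $M$. Then $\Xi=c_0w\log(e^\gamma M)$, so $\Xi^{-1}\asymp\log N/\log M$.
\item[(S)] $|w|L_\mu\le1/4$, with $w$ of either sign. This is needed only in Section \ref{s4}.
\end{itemize}
Let $\kappa=1-\hat Q^0_21$ at $E=\mu$, $\xi=0$. Then $1/\kappa=\sum_zR_\mu(z)=u^2/\mu+O(1)$.

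\begin{lemma}\label{pair}
In both regimes, at $E=\mu$ and $\xi=0$, the function $\varphi=\kappa\,\hat\sG1$ is finite and satisfies
\begin{equation}\label{phi}
\hat Q_2\varphi=\varphi-\kappa,\qquad c\le\varphi\le C/\Xi,\qquad\|\varphi-\psi/\Xi\|_{\mathcal B}\le C\mu^{1/5}.
\end{equation}
For every $n$,
\begin{equation}\label{rowcol}
\sup_z\sum_{z'}\sG_n(z,z')+\sup_{z'}\sum_z\sG_n(z,z')\le Ce^{\mu n}/\Xi.
\end{equation}
In regime (C) the following are also satisfied.
\begin{itemize}
\item[(i)] With $\vartheta(r)=(r\log M)^{-1}+r^{-3/2}$ and $C$ independent of $M$,
\[
|\varphi(z+y)/\varphi(z)-1|\le C\br y^C\vartheta(\br z).
\]
\item[(ii)] $\sum_{z,y,z',n}e^{-\mu n}\br z\br{z'}|\sT(z;y,z';n)|\le C(\log N)^3$.
\item[(iii)] If $\operatorname{Re}E=\mu$ and $\nu\le N^{-1/4}$, then
\[
c_0\sum_{z,z'}\hat\sT(z,z')=\frac1{\log\big(e^\gamma N(E+\xi\cdot\Sigma\xi/4)\big)}+O(N^{-1/9}).
\]
\end{itemize}
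\end{lemma}

\begin{proof}
By (\ref{Wb}) and (\ref{Rexp}), the operator $1-R\hat W$ differs from
\[
f\mapsto(1+\fa\sW)f-L\sum_z(\sW f)(z)
\]
by $O(\nu^{1/2}\log(1/\mu))$ in norm. The latter is a rank-one perturbation of an invertible operator. In both regimes, and for the frequencies in (iii), we have $|1-wL|\ge\Xi\ge c/\log(1/\mu)$. Its inverse therefore has norm $O(\log^2(1/\mu))$, and it maps $1$ to $\psi/(1-wL)$. Hence $1-R\hat W$ has an inverse obeying the same bound, and
\begin{equation}\label{res}
\big\|(1-R\hat W)^{-1}1-\psi/(1-wL)\big\|_{\mathcal B}\le C\nu^{1/2}\log^C(1/\mu).
\end{equation}

Take $E=\mu$ and $\xi=0$. For the moment, \emph{define} $\varphi=(1-R_\mu\hat W)^{-1}1$. Then $\varphi=1+R_\mu\sigma$, where $\sigma=\hat W\varphi$ satisfies
\[
|\sigma(z)|\le C\Xi^{-1}e^{-c|z|},\qquad q:=\sum\sigma=w/\Xi+O(\mu^{1/5}).
\]
Applying $1-\hat Q^0_2$ gives $\hat Q_2\varphi=\varphi-\kappa$. By (\ref{Rb}),
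\begin{equation}\label{far}
\varphi(z)=1+qR_\mu(z)+O(\Xi^{-1}\br z^{-1}).
\end{equation}

We claim that $\varphi\asymp1+qR_\mu\ge c$, with constants independent of $M$. In regime (S), $|q|R_\mu\le1/2$ and $\Xi\asymp1$. In regime (C), $q\asymp1/\log M$, and $qR_\mu(z)\asymp\Xi^{-1}$ for $|z|\le\mu^{-1/4}$. For larger $|z|$ the error in (\ref{far}) is $o(1)$. In both regimes the claim follows outside a fixed finite set. On that set it follows from (\ref{res}), since $\psi\to h_2>0$ as $\lambda\to0$.

Thus $\varphi$ is a bounded strict supersolution, bounded away from zero. Hence $\sum_m\hat Q_2^m1$ converges and equals $\varphi/\kappa$. This proves (\ref{phi}).

The kernel $e^{-\mu n}Q_2(z;y,z';n)\varphi(z')/\varphi(z)$ is sub-Markov, and the chain it defines visits each level at most once. This gives the first bound in (\ref{rowcol}).

For the second bound, let $\varphi^*=(1-R_\mu\hat W^\top)^{-1}1$. The constant $w$ is unchanged by transposition. So $\varphi^*$ satisfies (\ref{far}) and $\varphi^*\hat Q_2=\varphi^*-\kappa$, and it is bounded below outside a fixed finite set. Its negative part is finitely supported and satisfies $\varphi^*_-\le\varphi^*_-\hat Q_2$. Pairing with $\varphi$ shows that $\varphi_-^*=0$. Irreducibility then gives $\varphi^*\ge c$ everywhere. We conclude as before, with the reversed chain.

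\emph{Proof of part (i).} By (\ref{Rb}),
\[
|\varphi(z+y)-\varphi(z)|\le C\br y^C\big(q\br z^{-1}+\Xi^{-1}\br z^{-2}\big).
\]
Also $\Xi^{-1}\le C(1+qR_\mu(0))\le C\varphi(z)\log(2+|z|)$, by the gradient bound on $R_\mu$. Divide by $\varphi(z)$.

\emph{Proof of parts (ii) and (iii).} The series for $\hat\sG$ converges absolutely when $\operatorname{Re}E=\mu$, and $\hat\sG=R+R\hat W\hat\sG$. Hence $\|\hat\sG(\cdot,z')\|_{\mathcal B}\le C(\log N)^3$ at $E=\mu$, $\xi=0$. Together with Lemma \ref{reg}(iii), this gives (ii). Moreover $\hat\sT1=\hat W(1-R\hat W)^{-1}1$. By (\ref{res}), the sum of its entries is $(1/w-L)^{-1}+O(N^{-1/9})$. Now use (\ref{defN}).
\end{proof}

For the reference polymer, put $s^2=e^{\beta^2}-1$. Then $\sW(z,z')=s^2\mathbf 1_{z=0}Q_2^0(0,z')$. So $\psi=1-w\fa$ and $1/w=1+s^{-2}$. Equation (\ref{defN}) reads $s^{-2}=R_N+o(1)$, which is (\ref{csz}) with $\theta=0$. From now on we choose $\beta=\beta(\lambda)$ so that \emph{the polymer and the walk have exactly the same $N$}.

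\subsection{Three walks}\label{s3w}

For $\bx\in(\Z^2)^3$ with mean $\bar x$, let $\rho(\bx)=(1+\sum_i|x_i-\bar x|^2)^{1/2}$. In this subsection we use the norm $|x|^2=x\cdot\Sigma(0)^{-1}x$.

\begin{lemma}\label{three}
Fix $\alpha\in(0,2)$. For small $\lambda$ with $w>0$, and all $\bx$,
\begin{align}
\max_{n\le\bar tN}\sum_\by\sG_n^{(3)}(\bx,\by)\rho(\by)^{-\alpha}&\le C(\log N)^3\rho(\bx)^{-\alpha},\label{t1}\\
\sum_{n\le\bar tN}\sum_\by\sG_n^{(3)}(\bx,\by)\rho(\by)^{-\alpha-2}&\le C(\log N)^3\rho(\bx)^{-\alpha}.\label{t2}
\end{align}
\end{lemma}

\begin{proof}
We work in regime (C), with $M$ to be chosen, and in relative coordinates. All kernels include the factor $e^{-\mu n}$. Let $\Pi(\bx)=\prod_{i<j}\varphi(x_j-x_i)$. It is enough to find $\Phi\asymp\Pi\rho^{-\alpha}$ such that
\begin{equation}\label{super}
Q_3\Phi\le(1+C\mu-c\rho^{-2})\Phi.
\end{equation}
Indeed, every step gains at least one level, so a further discount $e^{-C\mu n}$ removes the term $C\mu$. Then (\ref{t1}) follows as (\ref{rowcol}) did, and (\ref{t2}) follows by telescoping. Here we use $c\le\Pi\le C(\log N)^3$.

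\smallskip
\noindent{\bf Step 1: the closest pair.} Suppose that $x_1,x_2$ are the closest pair. Let $z=x_2-x_1$ and $r=\br z$, so that $r\le C\rho$. For large $\rho$, the other two distances are of order $\rho$. Let $Q'$ be the kernel of the partition $\{1,2\},\{3\}$, and put
\[
P(\bx,\by)=Q'(\bx,\by)\,\varphi(y_2-y_1)/\varphi(z).
\]
This kernel describes the sub-Markov chain of Lemma \ref{pair} and an independent $Q_1$-chain, stopped at their first common level. In particular,
\begin{equation}\label{P1}
P1\le1.
\end{equation}
Write $\partial f=f(\by)-f(\bx)$, and $P[\,\cdot\,]$ for the sum over one step. By Lemmas \ref{reg}(iii) and \ref{pair}(i), $P-Q_3^0$ has total variation $O(\vartheta(r))$, even when weighted by a fixed power of the step.

Without the discount, $Q^0_3$ is a centered random walk on a four-dimensional lattice. By Lemma \ref{llt}, its covariance is proportional to that of three independent Brownian motions of covariance $\Sigma(\lambda)$, in relative coordinates. Suppose that $f$ is bounded by a polynomial in the step, and that its derivatives of order $j\le3$ are $O(\rho^{-j})$ within distance $c\rho$ of $\bx$. Taylor's formula gives, with a constant $c_2>0$ and the Laplacian $\Delta$ of our norm,
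\begin{equation}\label{tay}
P[\partial f]=c_2\Delta f+O\big((|\lambda|+\rho^{-1})\rho^{-2}+(\vartheta(r)+\mu)\rho^{-1}\big).
\end{equation}

\smallskip
\noindent{\bf Step 2: a subharmonic function for the pair.} We construct $\fu\ge0$ on $\Z^2$, equal to $|z|^{1/2}$ outside a finite set, such that for all large $M$ and small $\lambda$
\begin{equation}\label{sub}
P[\partial\fu]\ge c\,r^{-3/2}-C\mu\qquad\text{for all }z.
\end{equation}
In the plane, $\Delta|z|^{1/2}=\frac14|z|^{-3/2}$. The expansion (\ref{tay}), applied at scale $r$, gives (\ref{sub}) for $|z|^{1/2}$ when $|z|\ge r_0$. Here $r_0$ is a large constant which does not depend on $M$. The function $\fu_0=\max(|z|,r_0)^{1/2}$ then satisfies (\ref{sub}) for $|z|\ge r_0$. For $|z|<r_0$ it is at its minimum, so $P[\partial\fu_0]\ge0$.

As $\lambda\to0$, the ratios of $\varphi$ converge to those of $h_2$. So, on finite sets, the $z$-marginal of $P$ converges to a Markov kernel which does not depend on $M$. Let $\mathfrak t$ be the expected exit time of this chain from $\{|z|<r_0\}$. Then $P[\partial\mathfrak t]\to-1$ in that set, and $P[\partial\mathfrak t]\le Ce^{-cr}$ outside it. We take $\fu=\fu_0-\epsilon\mathfrak t$ with $\epsilon$ small.

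\smallskip
\noindent{\bf Step 3: large $\rho$.} Define
\[
F=\rho^{-\alpha}\Big(1-\epsilon_1\rho^{-1/2}\sum_{i<j}\fu(x_j-x_i)\Big).
\]
For small $\epsilon_1$, $F\asymp\rho^{-\alpha}$. In dimension four, $\Delta\rho^{-\alpha}=-\alpha(2-\alpha)\rho^{-\alpha-2}+O(\rho^{-\alpha-4})$. We apply (\ref{tay}) to all the terms of $F$ except the one containing $\fu(z)$. For that term, the product rule, (\ref{tay}) and (\ref{sub}) give
\[
\rho^\alpha P\big[\partial(\rho^{-\alpha-1/2}\fu)\big]\ge c\,r^{-3/2}\rho^{-1/2}-C\big(\rho^{-2}+r^{-1/2}\rho^{-3/2}+\vartheta(r)\rho^{-1}+\mu\big).
\]
Note that $r^{-1/2}\rho^{-3/2}=(r^{-3/2}\rho^{-1/2})^{1/3}(\rho^{-2})^{2/3}$, so this term is absorbed by Young's inequality. Fixing $\epsilon_1$ small, we get for large $\rho$
\begin{equation}\label{PF}
P[\partial F]/F\le-c\rho^{-2}-c\,r^{-3/2}\rho^{-1/2}+C\vartheta(r)\rho^{-1}+C\mu.
\end{equation}

Let $d_{13}$, $d_{23}$ and $d_F$ be the relative increments, over one step, of $\varphi(x_3-x_1)$, $\varphi(x_3-x_2)$ and $F$. Up to powers of the step,
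\[
|d_{13}|+|d_{23}|\le C\vartheta(\rho),\qquad|d_F|\le C(r\rho)^{-1/2}.
\]
Let $\mathfrak k=h_3/\prod_{i<j}h_2(x_j-x_i)$. By Lemma \ref{reg}(iii), $\mathfrak k-1$ and $Q_3-Q'$ are $O(e^{-c\rho})$. Therefore
\[
\frac{Q_3(\Pi\mathfrak kF)}{\Pi\mathfrak kF}=P\big[(1+d_{13})(1+d_{23})(1+d_F)\big]+O(e^{-c\rho}).
\]
We expand the product. The terms containing two or three of the $d$'s contribute $O(\vartheta(r)/\rho)$. Next, apply (\ref{P1}) to the partition $\{1,3\},\{2\}$, whose kernel is within $Ce^{-c\rho}$ of $Q_3^0$. This gives $Q_3^0[1+d_{13}]\le1+Ce^{-c\rho}$. Since $Q^0_31\ge1-C\mu$,
\[
P[d_{13}]\le C\big(\mu+e^{-c\rho}+\vartheta(r)\rho^{-1}\big).
\]
The same holds for $d_{23}$. Finally,
\[
\vartheta(r)\rho^{-1}\le C\big((\log M)^{-1}+\rho^{-1/2}\big)\,r^{-3/2}\rho^{-1/2}.
\]
We now fix $M$ large. By (\ref{P1}) and (\ref{PF}), $\Pi\mathfrak kF$ satisfies (\ref{super}) for $\rho\ge\rho_0$, where $\rho_0$ is a large constant.

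\smallskip
\noindent{\bf Step 4: bounded $\rho$.} Let $P_3$ be $Q_3$ conjugated by $\Pi\mathfrak k$. As $\lambda\to0$, it converges on finite sets to the Markov kernel $P_*=h_3^{-1}Q_3h_3$, taken at $\lambda=\mu=0$. Put $b=\min_{\rho<\rho_0}F$. Let $\mathfrak t_*$ be the expected exit time of $P_*$ from the finite set $\{F\ge b\}$, and let $\tilde F=\min(F,b)+\epsilon\mathfrak t_*$.

On $\{F\ge b\}$ we have $P_*\tilde F\le\tilde F-\epsilon$. Hence $P_3\tilde F\le\tilde F-\epsilon/2$ there, for small $\lambda$. Outside this set, $\tilde F=F$, $\rho\ge\rho_0$ and $P_3\tilde F\le P_3F+C\epsilon e^{-c\rho}$. For small $\epsilon$, the function $\Phi=\Pi\mathfrak k\tilde F$ thus satisfies (\ref{super}) everywhere.
\end{proof}

\subsection{Smoothing and covariance estimates}\label{ssm}

Define $\cZ_{s,t}$ as in (\ref{resc}), with $Z_{a,b}/u$ in place of $\mathcal P_{a,b}$. These measures are independent over disjoint intervals. We write $U\cZ V=\iint U(x)V(y)\,\cZ(dx,dy)$, and let $H$ denote convolution with $p_\delta$, where $\delta\ge N^{-1/2}$.

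Below, $U$ and $V$ are nonnegative random functions, independent of each other and of the environment. Summing over the rescaled lattice, put
\[
\|U\|_\circ=\fm\sum_x\E U(x)+\Big(\fm\sum_x\E U(x)^2\Big)^{1/2},\qquad\|V\|_\bullet=\sup_y\|V(y)\|_{L^2}.
\]
For each $z$ we have $\sum_x\E U(x)U(x+z)\le\sum_x\E U(x)^2$. Hence (\ref{rowcol}) gives
\begin{equation}\label{prop}
\|U\cZ H\|_\circ\le C\sqrt{\log N}\,\|U\|_\circ,\qquad\|H\cZ V\|_\bullet\le C\sqrt{\log N}\,\|V\|_\bullet.
\end{equation}
The left-hand sides may be evaluated on the lattice of either model.

\begin{lemma}\label{smooth}
The following are satisfied.
\begin{itemize}
\item[(i)] Averaging $U\cZ_{s,t}V$ over the environment on a set $J$ of levels changes it, in $L^2$, by at most $C(|J|/N)^{1/2}\log N\,\|U\|_\circ\|V\|_\bullet$.
\item[(ii)] If $r-s$ and $t-r$ are at least $2\sqrt\delta$, then
\[
\E|U\cZ_{s,t}V-U\cZ_{s,r}H\cZ_{r,t}V|\le C\delta^{1/4}(\log N)^2\|U\|_\circ\|V\|_\bullet.
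\]
\item[(iii)] Let $f,g\in C_c^\infty(\R^2)$ and $s<t$. Moving the initial or final level by a bounded amount changes $f\cZ_{s,t}g$ by $o(1)$ in $L^1$. So does averaging over a bounded number of levels.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Proof of part (i).} The squared error is the difference of the two second moments. Expand both over pairs of bridges. A pair which shares no site with level in $J$ contributes equally to both. Since all terms are nonnegative, the difference is at most the contribution to $\E(U\cZ_{s,t}V)^2$ of the remaining pairs.

Fix a level $j\in J$ containing a shared site, and isolate the irreducible piece which covers it. By Lemma \ref{reg}, the pieces which start $i$ levels below $j$ at separation $z$, and share a site on level $j$, have total weight at most $Ce^{-c(i+|z|)}$. We bound what precedes the piece by the column sums in (\ref{rowcol}), and what follows it by the row sums. Each $j$ then contributes at most $C\fm(\log N)^2\|U\|_\circ^2\|V\|_\bullet^2$.

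\emph{Proof of part (ii).} Let $a=\lfloor Nr\rfloor$ and $m=\lfloor\sqrt\delta N\rfloor$. In both expressions, average over the levels in $[a-m,a+m)$. By (i) and (\ref{prop}), the error is of the stated order.

Now split each path at its first cut $j\ge a-m$ and its last cut $j'\le a+m$. Paths with $j>a-m/2$ or $j'<a+m/2$ have total mean $O(e^{-cm})\|U\|_\circ\|V\|_\bullet$, by Lemmas \ref{reg} and \ref{llt}.

For the other paths, the parts before $j$ and after $j'$ are the same in both expressions, and they are independent. The middle part is $G_{j'-j}$ in the first expression. In the second it is $u^{-1}G_{a-j}\mathsf HG_{j'-a}$, where $\mathsf H(y,y')=\fm\,p_\delta(\iota_a(y)-\iota_a(y'))$. By Lemma \ref{llt}, the $\ell^1$ distance between these two kernels is at most
\[
C\big(m^{-1/2}+(\delta N/m)^{1/2}+(\delta N)^{-1/2}\big)\le C\delta^{1/4}.
\]

\emph{Proof of part (iii).} The last claim follows from (i). For the first, average over $m=\lfloor N^{1/2}\rfloor$ levels at the end concerned, and split at a cut as above. It remains to compare $G_n$ and $G_{n+j}$ for $n\ge m/2$ and bounded $j$, which is done by Lemma \ref{llt}.
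\end{proof}

We use the superscript $\mathrm A$ for the walk and $\mathrm B$ for the polymer.

\begin{lemma}\label{match}
Let $\delta\le r'-r\le1$, and let $K(x,y)=p_\delta(\cdot-x)\,\cZ_{r,r'}\,p_\delta(\cdot-y)$. The means $\E K(x,y)$ for the two models differ by at most $C\delta^{-C}N^{-1/200}$, uniformly in $x,y$. The same holds for the covariances $\operatorname{Cov}(K(x,y),K(x',y'))$.
\end{lemma}

\begin{proof}
The statement about the means follows from Lemma \ref{llt}. By (\ref{dyson}), the covariance is a sum in which the two initial test functions evolve under $G_j$, then $\sT$ acts, and the two final test functions evolve backwards under $G_{j'}$.

Discard the terms with $\min(j,j')<N^{1/2}$. In the others, use Lemma \ref{llt} to replace each evolved test function by $u$ times its heat evolution. Then set $z=z'=0$ in these four functions, and replace the sums over the initial level and position of $\sT$ by integrals. By Lemma \ref{pair}(ii), the total error is $O(\delta^{-C}N^{-1/5})$. Since $u^2N\fm=4\pi c_0$, the result is $4\pi\int\Psi\,d\zeta$, where
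\[
\zeta=c_0\sum_{z,y,z',n}\sT(z;y,z';n)\,\delta_{(n/N,\,\iota_n(y))}
\]
and
\[
\Psi(s,\mathsf y)=\int_0^{(r'-r-s)_+}\!\!\int p_{\delta+a}(\mathsf z-x)\,p_{\delta+a}(\mathsf z-x')\,p_{\delta+b}(\mathsf z+\mathsf y-y)\,p_{\delta+b}(\mathsf z+\mathsf y-y')\,d\mathsf z\,da,
\]
with $b=r'-r-s-a$. The function $\Psi$ is the same for both models. Extend it evenly in $s$. Then $e^{Ms}\Psi$ has Lipschitz and $L^1$ norms at most $C\delta^{-C}$.

By Lemma \ref{pair}(ii), the measure $e^{-Ms}(\zeta^{\mathrm A}-\zeta^{\mathrm B})$ has total variation $O((\log N)^3)$. By Lemma \ref{pair}(iii), its Fourier transform is $O(N^{-1/9})$ at frequencies up to $N^{1/100}$, because the main term in rescaled variables is the same for both models. Convolve $e^{Ms}\Psi$ with an approximate identity supported on these frequencies. We obtain
\[
\Big|\int\Psi\,d(\zeta^{\mathrm A}-\zeta^{\mathrm B})\Big|\le C\delta^{-C}\big(N^{-1/100}(\log N)^3+N^{3/100-1/9}\big).\qedhere
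\]
\end{proof}

\subsection{Proof of Theorem \ref{one} and Corollary \ref{cor}}\label{sli}

For the polymer, choose the matrix $A$ so that $\iota_n$ is $\sqrt{2/N}$ times the position of the simple random walk. Then $\cZ^{\mathrm B}$ converges to $\mathscr Z$ by \cite[Theorem 1.1]{CSZ}. The conventions there, on rounding and on the weight at the initial time, are immaterial by Lemma \ref{smooth}(iii).

Fix finitely many intervals $[s_j,t_j]$ and nonnegative $f_j,g_j\in C_c^\infty(\R^2)$. Fix also a function $\Theta$ with bounded derivatives of order at most three. We will show that $\E\,\Theta((f_j\cZ_{s_j,t_j}g_j)_j)$ differs by $o(1)$ between the two models, which we take independent. Since first moments are locally bounded, this gives the convergence of $\cZ^{\mathrm A}$.

Let $\varepsilon=N^{-\kappa_0}$ and $\delta=\varepsilon^5$, where $\kappa_0>0$ is a small constant. Take a grid of times, with spacings in $[\varepsilon,2\varepsilon]$, which contains all the $s_j$ and $t_j$.

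\smallskip
\noindent{\bf Step 1: interpolation.} We drop the index $j$. For a grid point $r\in[s,t]$, consider the measures
\[
U_0^r=f\cZ^{\mathrm A}_{s,r},\qquad V_0^r=\cZ^{\mathrm B}_{r,t}\,g,
\]
with $U_0^s=f\,dx$ and $V_0^t=g\,dx$. By (\ref{rowcol}), their total masses have second moments $O(\log N)$. Put $Y(r)=U_0^rHV_0^r$, and extend $Y$ as a constant to the left of $s$ and to the right of $t$. Then $Y(s)$ and $Y(t)$ are within $o(1)$ in $L^1$ of $f\cZ^{\mathrm B}_{s,t}g$ and $f\cZ^{\mathrm A}_{s,t}g$, respectively.

Let $r<r'$ be consecutive grid points in $[s,t]$. Put $U=U_0^rH$ and $V=HV_0^{r'}$. By Lemma \ref{smooth}(ii) and (\ref{prop}),
\begin{equation}\label{swap}
Y(r')=U\cZ^{\mathrm A}_{r,r'}V+\mathrm{error},\qquad Y(r)=U\cZ^{\mathrm B}_{r,r'}V+\mathrm{error},
\end{equation}
with errors $O(\varepsilon^{5/4}(\log N)^C)$ in $L^1$. When $r=s$ or $r'=t$, we use instead that $fH$ and $Hg$ are close to $f$ and $g$. The sum of these errors over the grid tends to $0$. If $[r,r']\not\subset[s,t]$, then $Y(r)=Y(r')$, and this variable is independent of both environments in the block.

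\smallskip
\noindent{\bf Step 2: the first two orders.} Condition on everything outside the block $[r,r']$. Write each main term in (\ref{swap}) as its conditional mean plus a centered part $\mathcal D$. Note that
\[
U\cZ_{r,r'}V=\iint U^r_0(dx)\,K(x,y)\,V_0^{r'}(dy).
\]
By Lemma \ref{match}, the conditional means and covariances of the two models differ by $O(\delta^{-C}N^{-1/200}(\log N)^2)$ in $L^1$. If $\kappa_0$ is small enough, this is $o(\varepsilon)$. So we may center both vectors at the same conditional mean and expand $\Theta$ to second order. It remains to prove, for each $j$ and for the block of either model, that
\begin{equation}\label{rem}
\sum_r\E\min(\mathcal D^2,|\mathcal D|^3)\to0.
\end{equation}

\smallskip
\noindent{\bf Step 3: the remainder.} Fix $\eta>0$, much smaller than $\kappa_0$, and let $\varpi=\varepsilon^{1/2}N^\eta$. Define $\mathcal D'$ like $\mathcal D$, with two restrictions. The starting point must lie in the ball of radius $N^\eta$. The bridge must stay within rescaled distance $\varpi$ of the line of slope $v$ through its starting point.

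By Lemmas \ref{reg} and \ref{llt}, the omitted paths have mean weight smaller than any power of $N$. This is also true in $L^2$. Indeed, (\ref{t1}) gives $\E Z(x,y)^3\le C(\log N)^3$. So any partial sum $Z'(x,y)$ of $Z(x,y)$ satisfies
\[
\|Z'(x,y)\|_{L^2}\le C\log N\,(\E Z'(x,y))^{1/4},
\]
and we can sum over the endpoints using Lemma \ref{llt}. Hence $\|\mathcal D-\mathcal D'\|_{L^2}$ is smaller than any power of $N$. Since $\min(\mathcal D^2,|\mathcal D|^3)\le C(|\mathcal D'|^3+|\mathcal D-\mathcal D'|^2)$, it suffices to bound $\E|\mathcal D'|^3$.

Tile the plane with squares $B$ of side $\varpi$, and write $\mathcal D'=\sum_B\mathcal D_B$ according to the starting point. There are $O(1/\varepsilon)$ terms. Given $U$ and $V$, they are centered and have a bounded range of dependence. We split them into a bounded number of independent families. The Marcinkiewicz--Zygmund and H\"older inequalities then give
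\[
\E|\mathcal D'|^3\le C\varepsilon^{-1/2}\sum_B\E|\mathcal D_B|^3.
\]
Now apply (\ref{t1}) with $\alpha=\eta$. In the definition of $V$, and in the restricted block, all endpoints lie within lattice distance $C\sqrt N$ of each other. So $V(y)$, and the total restricted weight from one point, have third moments at most $CN^\eta$. By Minkowski's inequality and the Gaussian decay of $p_\delta$,
\[
\sum_B\E|\mathcal D_B|^3\le CN^{2\eta}\,m(r),\qquad m(r):=\sum_B\E\,U_0^r(B)^3.
\]

We have $m(s)\le C\varpi^4$. Let $r>s$ and $r''\in[r+\varepsilon/2,r+\varepsilon]$, and let $B^+$ be the union of $B$ and its eight neighbors. Keeping only the bridges with a cut at $r$, we see that the conditional mean of $U_0^{r''}(B^+)$, given the levels below $r$, is at least $c\,U_0^r(B)$. Jensen's inequality gives $m(r)\le Cm(r'')$. We can therefore compare the sum over the grid with the sum over all levels.

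Three points in the same square have $\rho\le C\varpi\sqrt N$. Also $\fm^3\sum_\bx\rho(\bx)^{-3/2}\prod_if(\iota(x_i))\le CN^{-3/4}$. Hence (\ref{t2}) with $\alpha=3/2$ gives
\[
\sum_rm(r)\le C\varpi^4+\frac C{\varepsilon N}(\log N)^3N^{-3/4}(\varpi\sqrt N)^{7/2}\le C\varepsilon^{3/4}N^{4\eta}.
\]
Altogether, $\sum_r\E|\mathcal D'|^3\le C\varepsilon^{1/4}N^{6\eta}\to0$. This proves (\ref{rem}), so $\cZ^{\mathrm A}$ converges to $\mathscr Z$.

\smallskip
\noindent{\bf Step 4: backtracking below the starting level.} Splitting a path at its first cut above $a$, we have
\[
\mathcal P_{a,b}=\sum_{j\ge1}I_jZ_{a+j,b},
\]
where $I_j(x,y)$ is the weight of the initial $1$-tuples from $(a,x)$ to $(a+j,y)$. By Lemma \ref{reg}, discarding those of size larger than $k$ changes $f\mathcal P^\lambda_{s,t}g$ by at most $Ce^{-ck}$ in $L^1$.

After this truncation, the rows $I_j(x,\cdot)$ are bounded and independent of $Z_{a+j,b}$. They have a finite range of dependence in $x$. By (\ref{rowcol}), replacing them by their means costs at most $C_k(\fm\log N)^{1/2}$ in $L^2$. As $\lambda\to0$,
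\[
\sum_{j,y}\E I_j(0,y)\to P_0(D=\infty)^{-1}=1/u(0).
\]
Using the smoothness of $f$ and Lemma \ref{smooth}(iii), and then letting $k\to\infty$, we get $f\mathcal P^\lambda_{s,t}g-f\cZ^{\mathrm A}_{s,t}g\to0$ in $L^1$. This proves Theorem \ref{one}.

The same decomposition and Lemma \ref{llt} show that
\[
\E\mathcal P_{a,b}(x,y)=(1+o(1))\,\fm\,p_{t-s}(\iota_b(y)-\iota_a(x)),
\]
locally uniformly in the rescaled variables. The tilt cancels in the ratio $\mathcal P_{a,b}/\E\mathcal P_{a,b}$, and Corollary \ref{cor} follows. \qed

\section{The order of the critical scale}\label{s4}

Here we prove Theorem \ref{two}. We first show that if $w$ vanishes to third order in a direction $\eta$, then the linear form $\ell=\ell_\eta$ has a square integrable stationary corrector. We then show that such a corrector must be constant.

\smallskip
\noindent{\bf Step 1: expansion of $w$.} Let $\lambda=t\eta$ and $\mu=t^{20}$. Since $w=O(t)$, we are in regime (S). Put $\varsigma=(-\Lambda(\lambda),\lambda)$ and, for $\sx$ below level $m$,
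\[
V_m(\sx)=E_{\sx,\omega}\big[e^{\varsigma\cdot(X_{T_m}-\sx)}\big].
\]
We split one path at its first cut, and two paths at their first common cut. By Lemmas \ref{reg} and \ref{llt}, $\E V_m(0)=F_1(\lambda)+O(e^{-cm})$. By (\ref{phi}),
\[
\mu\sum_{m\ge1}e^{-\mu m}\,\E V_m(0)^2=\frac{F_2(\lambda)}{1-wL_\mu}+O(\mu^{1/5}).
\]
Here $F_1$ is $u$ times the total weight of the initial $1$-tuples. Similarly, $F_2$ is $u^2$ times the sum of $\psi$ against the initial pairs from the origin. Both are analytic, and both equal $1$ at $\lambda=0$, where $V_m=1$. With $F=F_2-2F_1+1$, we obtain
\begin{equation}\label{var}
0\le\mu\sum_{m\ge1}e^{-\mu m}\,\E(V_m(0)-1)^2=F(t\eta)+F_2(t\eta)\frac{wL_\mu}{1-wL_\mu}+O(t^4).
\end{equation}
Note that $F(0)=0$ and $L_\mu\asymp\log(1/|t|)$.

Write $w(t\eta)=w_1t+w_2t^2+O(t^3)$. If $w_1\ne0$, the right-hand side of (\ref{var}) is negative for one sign of $t$. So $w_1=0$. For the same reason $F(t\eta)=O(t^2)$. The logarithm then forces $w_2\ge0$. This proves the first statement of the theorem.

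From now on we assume that $w_2=0$, and we must prove that $\ell(\mathbf d)=0$ a.s. Under this assumption, (\ref{var}) is $O(t^2)$.

\smallskip
\noindent{\bf Step 2: the corrector.} By (\ref{var}), the stationary fields
\[
\chi^t(n,x)=\frac\mu t\sum_{m\ge1}e^{-\mu m}\big(V_{n+m}(n,x)-1\big)
\]
are bounded in $L^2$. Let $\chi$ be a weak limit as $t\to0$. It is a stationary field of square integrable functions of $\omega$. We have $V_m(\sx)=\sum_e\omega(\sx,e)e^{\varsigma\cdot e}V_m(\sx+e)$ and $\varsigma\cdot e=t\ell(e)+O(t^2)$. Shifting the index $m$ changes $\chi^t$ by $O(\mu/t)$ in $L^2$. Hence
\begin{equation}\label{harm}
\chi(0)=\ell(\mathbf d)+\sum_e\omega(0,e)\chi(e).
\end{equation}

Let $\omega'$ be obtained from $\omega$ by resampling site $0$. By the strong Markov property, for large $m$,
\[
V_m(\sx;\omega)-V_m(\sx;\omega')=e^{-\varsigma\cdot\sx}P_{\sx,\omega}(X\text{ visits }0\text{ before }T_m)\big(V_m(0;\omega)-V_m(0;\omega')\big).
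\]
The prefactor converges boundedly as $t\to0$ and $m\to\infty$. We get
\begin{equation}\label{infl}
\chi(\sx;\omega)-\chi(\sx;\omega')=P_{\sx,\omega}(X\text{ visits }0)\,\mathcal J,\qquad\mathcal J:=\chi(0;\omega)-\chi(0;\omega').
\end{equation}
We will show that $\mathcal J=0$.

\smallskip
\noindent{\bf Step 3: the flux through a site.} Now $\lambda=0$. Let
\[
\mathcal A_j=\sum_xP_{(-j,x),\omega}(X\text{ visits }0).
\]
This variable does not depend on $\omega(0,\cdot)$. Its mean is the expected number of sites of level $j$ visited by a walk from the origin, so it is at least $1$.

We claim that $\sup_j\E\mathcal A_j^2<\infty$. Consider two walks from level $-j$ which both visit $0$. If they have no common regeneration level in $(-j,0]$, then their initial pair reaches the origin. Its weight is summable over the starting points, by Lemma \ref{reg}. Otherwise, split the walks at their first and last common regeneration levels in $(-j,0]$. The first piece has an exponential moment. The middle part has bounded column sums, by (\ref{rowcol}) with $w=0$ and $\mu=c/j$. The next irreducible piece contains the origin, so its weight decays exponentially in the distance from its starting points to $0$. This proves the claim.

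Let $\mathcal A$ be a weak limit in $L^2$ of $\bar{\mathcal A}_n=n^{-1}\sum_{n<j\le2n}\mathcal A_j$. Then $\mathcal A\ge0$ and $\E\mathcal A\ge1$. A walk which visits $0$ goes next to $e$ with probability $\omega(0,e)$. So the translate of $\mathcal A$ to $e$ is at least $\omega(0,e)\mathcal A$. The event $\{\mathcal A>0\}$ is thus shift invariant, and $\mathcal A>0$ a.s.

\smallskip
\noindent{\bf Step 4: the corrector is constant.} Attach to every site an independent copy of its transition vector, to be used for resampling. Let $\phi$ be a bounded function of the environment in a finite box and of the copy at $0$. Suppose that it changes sign when the two vectors at $0$ are exchanged. Its translates $\phi_{\mathsf y}$ are centered and have a finite range of dependence.

Fix a large $K$, and let
\[
S_n=\sum_{|x|\le K\sqrt n}\big(\chi(0,x)-\E\chi(0)\big).
\]
By the mean ergodic theorem, $\E S_n^2=o(n^2)$. Let $\mathcal R_n$ be the set of sites $(j,\lfloor jv(0)\rfloor+y)$ with $n<j\le2n$ and $|y|\le\sqrt n$. It has cardinality of order $n^2$. By Bessel's inequality, $\sum_{\mathsf y\in\mathcal R_n}(\E[S_n\phi_{\mathsf y}])^2\le C\,\E S_n^2$. Hence the average of $\E[S_n\phi_{\mathsf y}]$ over $\mathcal R_n$ tends to $0$.

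On the other hand, exchange the two vectors at $\mathsf y=(j,\cdot)$ and use (\ref{infl}). This gives
\[
2\,\E[S_n\phi_{\mathsf y}]=\E[\mathcal A'_j\mathcal J\phi],
\]
where $\mathcal A'_j$ is $\mathcal A_j$ with the starting point restricted to the translated window.

The mean of $\mathcal A_j-\mathcal A_j'$ is at most the expected number of sites of level $j$, visited by a walk from the origin, at distance more than $(K-2)\sqrt n$ from $jv(0)$. These sites lie in the regeneration portion which covers level $j$. By Lemmas \ref{reg} and \ref{llt}, this mean tends to $0$ as $K\to\infty$, uniformly in $n$. Truncating $\mathcal J$ and using the $L^2$ bound of Step 3, the same holds for $\E[(\mathcal A_j-\mathcal A'_j)|\mathcal J|]$.

Letting $n\to\infty$ and then $K\to\infty$, we conclude that $\E[\mathcal A\mathcal J\phi]=0$ for every such $\phi$. The variable $\mathcal A\mathcal J$ is integrable and itself changes sign under the exchange. It therefore vanishes a.s., and so $\mathcal J=0$.

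By (\ref{infl}) and stationarity, $\chi(0)$ is unchanged when any one site is resampled. By Kolmogorov's zero--one law it is constant. Then (\ref{harm}) gives $\ell(\mathbf d)=0$ a.s., which proves Theorem \ref{two}. \qed

\end{document}
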